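\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Jc}{\mathcal{J}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
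\newcommand{\br}{\operatorname{br}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\FPdim}{\operatorname{FPdim}}

\title[Finitary monoidal categories and cyclotomic fields]
{Finitary monoidal categories and cyclotomic fields in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the split Grothendieck ring of a linear monoidal category with
finite-dimensional morphism spaces and finitely many indecomposable objects,
over an algebraically closed field of any characteristic. We prove that every
central idempotent of $K\otimes\C$ is defined over a cyclotomic field. The
category need not be semisimple, and its objects need not have duals. The
proof interpolates Brauer traces of rotation operators by a $p$-adic function,
whose form is then determined by the $p$-adic six exponentials theorem.

If $K\otimes\Q$ is semisimple or commutative, it follows that all irreducible
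representations of $K$ are defined over a cyclotomic field. This extends the
theorem of Etingof, Nikshych and Ostrik on fusion categories in
characteristic zero. We give applications to algebraic modules and to
Frobenius--Perron dimensions.
\end{abstract}

\maketitle

\section{Introduction}

A recurring question about a ring with a positive basis is whether it comes
from a monoidal category. Etingof, Nikshych and Ostrik found an arithmetic
obstruction: every irreducible representation of the Grothendieck ring of a
fusion category in characteristic zero is defined over a cyclotomic field
\cite[Theorem~8.51]{ENO}. Their proof passes to the Drinfeld center and uses
the Galois symmetry of modular data, due to de~Boer and Goeree \cite{dBG} and
to Coste and Gannon \cite{CG}. Asaeda and Yasuda \cite{AY}, and Calegari,
Morrison and Snyder \cite{CMS}, used the obstruction to exclude infinite
families of principal graphs of subfactors.

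In characteristic $p>0$, a fusion category of nonzero global dimension lifts
to characteristic zero, and the theorem applies to the lift. The case of
global dimension zero was left open in \cite[Section~9]{ENO}. There the center
is not semisimple, and categorical traces record integers only modulo $p$.
For symmetric categories one can use fiber functors instead. These were
constructed by Ostrik \cite{Ostrik} for symmetric fusion categories, and
recently for all finite symmetric tensor categories \cite{CF,OpenAI}. They take
values in the categories $\mathrm{Ver}_{p^n}$ of \cite{BEO}, whose
Frobenius--Perron dimensions are cyclotomic. All these arguments require duals.

We show that the obstruction is a consequence of finiteness alone. Let $\kk$
be an algebraically closed field. A monoidal category $\Cc$ is
\emph{finitary} if it is additive, idempotent complete and $\kk$-linear, with
bilinear tensor product, finite-dimensional morphism spaces and finitely many
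isomorphism classes of indecomposable objects. These classes form a basis of
the split Grothendieck ring $K(\Cc)$. Examples include fusion categories and
module categories of bialgebras of finite representation type. A finitary
$2$-category in the sense of Mazorchuk and Miemietz \cite{MM} gives a further
example, namely the direct sum of its morphism categories.

An individual object can have arbitrary eigenvalues. For instance, the
category of bimodules over $\kk^n$ has $K(\Cc)=M_n(\Z)$, and every matrix with
nonnegative integer entries is the class of an object. Our main result says
that this cannot happen in the center of $K(\Cc)$. Write $\zeta_M$ for a
primitive $M$th root of unity in $\C$.

\begin{theorem}\label{thm:main}
Let $\Cc$ be a finitary monoidal category over an algebraically closed field
of any characteristic. There is an integer $M\ge1$ such that every central
idempotent of $K(\Cc)\otimes\C$ lies in $K(\Cc)\otimes\Q(\zeta_M)$.
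Equivalently, the eigenvalues of every central element of $K(\Cc)$ lie in
$\Z[\zeta_M]$.
\end{theorem}

In many cases the center separates the representations of interest, and we
obtain the following statements.

\begin{theorem}\label{thm:applications}
Let $\kk$ be algebraically closed of any characteristic.
\begin{enumerate}
\item Suppose $\Cc$ is finitary and $K(\Cc)\otimes\Q$ is semisimple or
commutative. Then every irreducible complex representation of $K(\Cc)$ is
defined over a cyclotomic field. This applies to every fusion category
over $\kk$.
\item Let $X$ be a finite-dimensional module over a finite group scheme over
$\kk$ whose tensor powers involve only finitely many indecomposable modules.
Then every ring homomorphism from the Green ring to $\C$ sends $[X]$ to a
cyclotomic integer.
\item The Frobenius--Perron dimension of every object of a finite tensor
category over $\kk$ is a cyclotomic integer.
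\end{enumerate}
\end{theorem}

When $K(\Cc)\otimes\Q$ is neither semisimple nor commutative, we do not prove
that each irreducible character is cyclotomic. What the method gives in that
case, beyond Theorem~\ref{thm:main}, is the invariance of certain composition
multiplicities; see Theorem~\ref{thm:multiplicities}.

We outline the argument and its sources.

After specialization, $\Cc$ is defined over a finite field $\F_q$ of
characteristic $p$. To a simple $K(\Cc)$-module we attach a two-sided cell
$\Jc$, as in \cite{KM}, and a $\Cc$-bimodule category $\Mc$ with
indecomposable objects $\Jc$. For $W,V\in\Jc$, the functor
$X\mapsto W\otimes X\otimes V$ on $\Mc$ factors through a semisimple category.
For $2$-categories with adjunctions, a stronger statement of this kind was
proved by Kildetoft, Mackaay, Mazorchuk and Zimmermann \cite{KMMZ}. We also
use the Perron--Frobenius theorem, but apply it to ranks of morphisms, so that
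adjunctions are not needed.

Taking categorical traces, we obtain vector spaces $\Hc_{a,b}$ with
\[
\dim\Hc_{a,b}
=\tr\bigl(z\mapsto[W]^a\,z\,[V]^b\ \big|\ K(\Mc)\bigr).
\]
They carry commuting rotations of the $a$ factors $W$ and the $b$ factors $V$.
These are trace functors in the sense of Kaledin \cite{Kaledin}, and the traces
of the rotations are analogues of the generalized Frobenius--Schur indicators
of Ng and Schauenburg \cite{NS}. For coprime $a$ and $b$, both rotations are
powers of one operator $\tau$, and $\tau^{-ab}$ is a twist whose order is
bounded independently of $a$ and $b$. Let $\Phi(a,b)$ be the Brauer trace of a
suitable fixed power of $\tau$. For a prime $\ell$,
\begin{equation}\label{eq:intro-congruence}
\Phi(\ell,1)\equiv\dim\Hc_{\ell,1}\pmod{1-\zeta_\ell}.
\end{equation}
A congruence of this type underlies the Cauchy theorem of Kashina,
Sommerh\"auser and Zhu \cite{KSZ}. Brauer traces have also been used recently,
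in place of a lifting, to classify Hopf algebras of prime dimension
\cite{Cyclic}.

The main step is to determine $\Phi(\ell,1)$ without modular data. We realize
$\tau$ as a transfer operator of a lattice model on a torus, similar to the
models defined by Ocneanu's connections \cite{Ocneanu}. We then lift its
finitely many weights to characteristic zero in an arbitrary way. The lifted
weights satisfy no coherence equations, but their partition function can still
be computed along different directions of the torus. This gives
\[
\Phi(a,b)=\varphi(a/b)
\]
for a continuous function $\varphi$ on $\Z_p^\times$ and all pairs $(a,b)$ in a
suitable range. The Krull--Schmidt theorem makes $\varphi$ an exponential
polynomial near $1$. Its values at integers are algebraic, so the transcendence
theorems of Serre \cite{Serre} and Mahler \cite{Mahler} make it a linear
combination of rational powers of the variable. By
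\eqref{eq:intro-congruence}, the residue of $\dim\Hc_{\ell,1}$ modulo $\ell$ is
then given by a single algebraic number, for all large primes
$\ell\equiv1\pmod M$. The Chebotarev density theorem completes the proof.

Section~\ref{sec:cells} constructs $\Mc$. Section~\ref{sec:rotations} treats
the rotations and the twist, and Section~\ref{sec:lifts} proves the $p$-adic
continuity. The form of $\varphi$ is found in Section~\ref{sec:congruences}.
Theorems~\ref{thm:main} and~\ref{thm:applications} are proved in
Section~\ref{sec:cyclotomic}.

\section{Cells and bimodules}\label{sec:cells}

\subsection{Specialization to a finite field}

Over a finite field $\F$, we include in the definition of a finitary category
the condition that $\End(X)/\rad\End(X)=\F$ for every indecomposable object
$X$. A finite extension of scalars then leaves the Grothendieck ring unchanged.

\begin{lemma}\label{lem:specialization}
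For every finitary monoidal category $\Cc$ over $\kk$ there is a finitary
monoidal category $\Cc'$ over a finite field with $K(\Cc')\simeq K(\Cc)$.
\end{lemma}

\begin{proof}
Let $X_1,\ldots,X_n$ represent the indecomposable objects. Choose bases of the
spaces $\Hom(X_i,X_j)$ consisting of the identities and of bases of the
radical. Up to equivalence, objects are formal direct sums of the $X_i$ and
morphisms are matrices. Fix decompositions of $\one$ and of each
$X_i\otimes X_j$. Finitely many scalars then describe the compositions and
tensor products of basis morphisms, and the associativity and unit constraints
with their inverses. Let $\Lambda\subseteq\kk$ be the ring they generate. The
quotient of $\Lambda$ by a maximal ideal is a finite field.

The axioms of a monoidal category are polynomial identities in these scalars.
So is the assertion that the nonidentity basis morphisms span an ideal with a
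given vanishing power. All these identities survive in the quotient. In the
resulting monoidal category $\Cc'$, the objects $X_i$ are therefore pairwise
nonisomorphic, and their endomorphism rings are local with the required residue
field. Thus $\Cc'$ is finitary, and its tensor products decompose as in $\Cc$.
\end{proof}

Until the end of Section~\ref{sec:congruences}, $\Cc$ is a strict finitary
monoidal category over $\F=\F_q$, where $q$ is a power of $p$. We write its
tensor product by juxtaposition and put $K=K(\Cc)$ and $K_\C=K\otimes\C$.
Unadorned tensor products of $\F$-vector spaces are taken over $\F$.

\subsection{The category of a cell}\label{sec:cell-category}

For indecomposable objects, write $X\preceq Y$ if $Y$ is a direct summand of
$UXU'$ for some $U,U'\in\Cc$. The equivalence classes of this preorder are the
two-sided cells \cite{MM}. Fix a simple $K_\C$-module $E$. Choose a cell $\Jc$
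that is maximal among those containing an object whose class acts nontrivially
on $E$. Let $K_{\succeq}$ and $K_{\succ}$ be the ideals of $K$ spanned by the
indecomposable objects $Y\succeq\Jc$ and $Y\succ\Jc$, respectively. Set
\[
I=K_{\succeq}/K_{\succ},\qquad G=\bigoplus_{X\in\Jc}X.
\]
Thus $I$ is a $K$-bimodule with basis $\Jc$. The ideal $K_\succ$ annihilates
$E$, whereas $K_\succeq$ does not. Since $\End_\C(E)$ is a simple algebra, the
action gives a surjection
\begin{equation}\label{eq:apex}
I\otimes\C\twoheadrightarrow\End_\C(E).
\end{equation}

In particular, some product $Y_1Y_2Y_3$ of members of $\Jc$ has a summand in
$\Jc$. Let $X,X'\in\Jc$. Then $X'$ is a summand of some $UY_1Y_2Y_3U'$, and
$Y_2$ is a summand of some $U_1XU_1'$. Hence $X'$ is a summand of $WXV$ for
indecomposable summands $W$ of $UY_1U_1$ and $V$ of $U_1'Y_3U'$. Both $W$ and
$V$ lie between $\Jc$ and $X'$, so they belong to $\Jc$. Therefore
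\begin{equation}\label{eq:positive}
X'\text{ is a direct summand of }GXG\qquad(X,X'\in\Jc).
\end{equation}

In a finitary category, every morphism $f$ is isomorphic to
$\id_Q\oplus f'$ with $f'$ in the radical. The object $Q$ is determined up to
isomorphism, and we call it the \emph{split part} of $f$. Let $\Cc_\succeq$ be
the full subcategory of direct sums of indecomposable objects $Y\succeq\Jc$.
Its morphisms whose split part has no summand in $\Jc$ form an ideal
$\mathcal N$. Put
\[
\mathcal I=\{f:UfU'\in\mathcal N\text{ for all }U,U'\in\Cc\},
\qquad \Mc=\Cc_\succeq/\mathcal I.
\]
The category $\Cc$ acts strictly on both sides of $\Mc$. The objects
$Y\succ\Jc$ become zero in $\Mc$ and act on it by zero. The members of $\Jc$
remain indecomposable and pairwise nonisomorphic. Thus $K(\Mc)=I$, and the
radical of $\Mc$ is $\mathcal N/\mathcal I$.

If $f$ is a nonzero morphism of $\Mc$, then some $UfU'$ has a nonzero split
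part. So does $GUfU'G$, by \eqref{eq:positive}. The indecomposable summands of
$GU$ and $U'G$ either belong to $\Jc$ or act by zero. Consequently
\begin{equation}\label{eq:simple}
f\ne0\quad\Longrightarrow\quad GfG\text{ has a nonzero split part in }\Mc.
\end{equation}

\begin{lemma}\label{lem:split}
Let $W,V\in\Cc_\succeq$, and let $f$ be a morphism of $\Mc$. Then $WfV$ is
isomorphic to the direct sum of an identity and a zero morphism.
\end{lemma}

\begin{proof}
By \eqref{eq:positive}, the functor $T(X)=GXG$ acts on $I$ by a matrix with
positive entries. Let $\mu$ be its Perron--Frobenius eigenvalue. There is an
additive function $d$ on objects of $\Mc$, positive on nonzero objects, with
$d(TX)=\mu\,d(X)$. For $f\simeq\id_Q\oplus f'$ with $f'$ in the radical, put
\[
r(f)=d(Q),\qquad \varepsilon(f)=r(Tf)-\mu\,r(f)=r(Tf').
\]
Both functions are nonnegative and additive on direct sums. By
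\eqref{eq:simple}, $\varepsilon(f)=0$ if and only if $f'=0$.

Let $X$ be the source of $f$. The sequence $\mu^{-k}r(T^kf)$ is nondecreasing
and bounded by $d(X)$. Its successive differences are
$\mu^{-k-1}\varepsilon(T^kf)$, so
\[
\mu^{-k}\varepsilon(T^kf)\longrightarrow0.
\]
On the other hand, the matrices of $\mu^{-k}T^k$ converge to a matrix with
positive entries. Hence there is $c>0$ such that $G^{2k+1}=T^k(G)$ contains at
least $c\mu^k$ copies of $G$ for all large $k$. It follows that
\[
\varepsilon(T^{2k+1}f)=\varepsilon(G^{2k+1}fG^{2k+1})
\ge c^2\mu^{2k}\varepsilon(GfG).
\]
Thus $\varepsilon(GfG)=0$, and additivity gives $\varepsilon(WfV)=0$.
\end{proof}

Let $P$ denote the object $G$ viewed in $\Mc$. Put $A=\End_\Mc(P)$, and let
$e_i$ be the idempotents of $A$ corresponding to the members of $\Jc$.
A linear endofunctor $F$ of $\Mc$ gives an $A$-bimodule
\[
B_F=\Hom_\Mc(P,FP),\qquad x\cdot f\cdot y=F(x)\circ f\circ y,
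\]
which is projective as a right module. The natural map
$\Hom(P,X)\otimes_AB_F\to\Hom(P,FX)$ is bijective for $X=P$, and hence for all
$X$. In particular, there are associative bimodule isomorphisms
\begin{equation}\label{eq:composition}
B_{F'}\otimes_AB_F\simeq B_{FF'},\qquad f'\otimes f\mapsto F(f')\circ f.
\end{equation}

\begin{proposition}\label{prop:induced}
Let $W,V\in\Cc_\succeq$ and $D(X)=WXV$. There are finite-dimensional left
$A$-modules $Y_i$ and a bimodule isomorphism
\[
B_D\simeq\bigoplus_iY_i\otimes e_iA.
\]
\end{proposition}

\begin{proof}
Write $B=B_D$, $\mathfrak r=\rad A$, $Y=B/B\mathfrak r$ and $Y_i=Ye_i$.
A finite-dimensional right $A$-module $Z$ is the cokernel of $\Hom(P,f)$ for
some $f$. Then $Z\otimes_AB$ is the cokernel of $\Hom(P,Df)$, and it is
projective by Lemma~\ref{lem:split}. Its top is $Z\otimes_AY$, so
\[
\dim Z\otimes_AB=\sum_i\dim(Z\otimes_AY_i)\dim e_iA.
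\]
As $B$ is right projective, $B\mathfrak r\simeq B\otimes_A\mathfrak r$.
A composition series of the left module $\mathfrak r$ thus gives a filtration
of the left module $B\mathfrak r$ with factors $Y_i$, each occurring
$\dim e_iA-1$ times. By right exactness,
\[
\dim Z\otimes_AB\mathfrak r\le\dim Z\otimes_AB-\dim Z\otimes_AY.
\]
Hence $Z\otimes_AB\mathfrak r\to Z\otimes_AB$ is injective for every $Z$.
Take $Z=(B\mathfrak r)^*$ and dualize. The restriction map
$\Hom_A(B,B\mathfrak r)\to\Hom_A(B\mathfrak r,B\mathfrak r)$ on homomorphisms
of left modules is then surjective. So $B\to Y$ has a left $A$-linear section
$\iota$.

The map $\bigoplus_iY_i\otimes e_iA\to B$, $y\otimes x\mapsto\iota(y)x$, is a
bimodule homomorphism. It is surjective by Nakayama's lemma. The dimension
formula above, with $Z=A$, shows that it is bijective.
\end{proof}

\section{Rotations and the twist}\label{sec:rotations}

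For a linear endofunctor $F$ of $\Mc$, let $\Tr F$ be the quotient of
$\bigoplus_X\Hom(X,FX)$ by the relations
\begin{equation}\label{eq:trace-relation}
[X,g\circ u]=[X',F(u)\circ g],
\qquad u:X\to X',\quad g:X'\to FX.
\end{equation}
Every object is a summand of a direct sum of copies of $P$, so
$\Tr F\simeq B_F/[A,B_F]$. Taking $u=f$ and $g=\id_{FX}$ gives
\begin{equation}\label{eq:full-turn}
[X,f]=[FX,Ff].
\end{equation}
There is a well-defined map
\begin{equation}\label{eq:cyclic-map}
\Tr(FF')\longrightarrow\Tr(F'F),\qquad [X,f]\longmapsto[F'X,F'f].
\end{equation}
Under \eqref{eq:composition}, it sends the class of $f'\otimes f$ to that of
$f\otimes f'$. Indeed, \eqref{eq:trace-relation} gives
$[F'P,F'F(f')\circ F'(f)]=[P,F'(f)\circ f']$.

For $W,V\in\Cc$ and $w,v\in K$, define
\[
\Hc(W,V)=\Tr(X\mapsto WXV),\qquad
\Gamma(w,v)=\tr(z\mapsto wzv\mid I).
\]

\begin{lemma}\label{lem:dimension}
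If $W,V\in\Cc_\succeq$, then $\dim\Hc(W,V)=\Gamma([W],[V])$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:induced}, it is enough to consider a bimodule
$B=Y\otimes e_iA$. Here $B/[A,B]\simeq e_iY$. The functor $-\otimes_AB$ sends
$e_jA$ to $\dim e_jY$ copies of $e_iA$. Its trace on the Grothendieck group of
projective modules is therefore also $\dim e_iY$.
\end{proof}

The space $\Hc(W,V)$ is functorial in both variables. As special cases of
\eqref{eq:cyclic-map}, we have the rotations
\begin{align*}
\lambda&:\Hc(W_1W_2,V)\to\Hc(W_2W_1,V),& [X,f]&\mapsto[W_2X,W_2f],\\
\rho&:\Hc(W,V_1V_2)\to\Hc(W,V_2V_1),& [X,f]&\mapsto[XV_1,fV_1].
\end{align*}
The formulas show that they commute, that $\lambda$ is natural in $V$, and
that $\rho$ is natural in $W$.

The \emph{twist} of $\Hc(W,V)$ is the operator $\theta[X,f]=[WX,Wf]$. It is
natural in $V$. By \eqref{eq:full-turn}, it has the inverse
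$[X,f]\mapsto[XV,fV]$, so it is natural in $W$ as well. Let $G_0$ be the direct
sum of all indecomposable objects of $\Cc$, and let $N$ be the prime-to-$p$
part of the order of $\theta$ on the finite space $\Hc(G_0,G_0)$. By
naturality,
\begin{equation}\label{eq:twist-order}
\theta^N\text{ is unipotent on every }\Hc(W,V).
\end{equation}

Fix $W,V\in\Jc$ until the end of Section~\ref{sec:congruences}. For $a,b\ge1$,
set $\Hc_{a,b}=\Hc(W^a,V^b)$. On this space, $\lambda$ and $\rho$ denote the
rotations by one factor $W$ and one factor $V$. Thus
\begin{equation}\label{eq:rotation-orders}
\lambda^a=\theta,\qquad \rho^b=\theta^{-1}.
\end{equation}

We regard $\overline\Q$ as a subfield of $\C$ and fix an embedding
$\overline\Q\hookrightarrow\overline\Q_p$. The \emph{Brauer trace} $\br(g)$ of
an operator $g$ on a finite-dimensional $\F$-vector space is the sum of the
Teichm\"uller lifts of its nonzero eigenvalues, counted with multiplicity. It
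is an algebraic integer. Since the $q$th power map permutes the eigenvalues,
\begin{equation}\label{eq:frobenius}
\br(g^q)=\br(g).
\end{equation}

\begin{proposition}\label{prop:finite-rank}
After a finite extension of $\F$, there are an integer $r$ and functions
$\alpha_i,\beta_i$, $1\le i\le r$, such that
\[
\br\bigl(\lambda^{Nx}\rho^{Ny}\mid\Hc_{a,b}\bigr)
=\sum_{i=1}^r\alpha_i(a,x)\,\beta_i(b,y)
\qquad(a,b\ge1,\ x,y\in\Z).
\]
The value $\alpha_i(a,x)$ depends only on $a$ and $x\bmod a$, and
$\alpha_i(a,qx)=\alpha_i(a,x)$. The same holds for $\beta_i(b,y)$ with respect
to $b$ and $y$.
\end{proposition}

\begin{proof}
Consider linear functors $U$ from $\Cc$ to finite-dimensional vector spaces,
equipped with maps $\lambda:U(W_1W_2)\to U(W_2W_1)$. Take as morphisms the
natural transformations commuting with these maps. A morphism is determined by
its value at $G_0$, and idempotents split. The Krull--Schmidt theorem therefore
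holds in this category. Its morphism spaces commute with finite extensions of
scalars.

Let $U_1,\ldots,U_r$ be the distinct indecomposable summands of $\Hc(-,G_0)$.
Enlarge $\F$ so that their endomorphism rings have residue field $\F$. This
does not affect $N$ or Proposition~\ref{prop:induced}. Since $V^b$ is a summand
of a direct sum of copies of $G_0$, we have
\[
Q:=\Hc(-,V^b)\simeq\bigoplus_{i=1}^rU_i\otimes M_{i,b}
\]
for some vector spaces $M_{i,b}$. The rotation $\rho$ is an automorphism of
$Q$. Let $(\rho_{i,b})_i$ be its image in
$\End(Q)/\rad\End(Q)=\prod_i\End(M_{i,b})$.

Over a field containing the eigenvalues of $\rho$, the object $Q$ is the direct
sum of the generalized eigenobjects $Q_\xi$ of $\rho$. The multiplicity of
$U_i$ in $Q_\xi$ is the multiplicity of $\xi$ as an eigenvalue of $\rho_{i,b}$.
Evaluating this decomposition at $W^a$ gives the stated formula, with
\[
\alpha_i(a,x)=\br\bigl(\lambda^{Nx}\mid U_i(W^a)\bigr),\qquad
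\beta_i(b,y)=\br\bigl(\rho_{i,b}^{Ny}\bigr).
\]
By \eqref{eq:twist-order} and \eqref{eq:rotation-orders}, the operators
$\lambda^{Na}$ and $\rho_{i,b}^{Nb}$ are unipotent. This proves the
periodicity. The invariance under multiplication by $q$ is
\eqref{eq:frobenius}.
\end{proof}

From now on $\F=\F_q$ denotes the enlarged field. For coprime $a$ and $b$,
choose integers $x,y$ with $ya-xb=1$, and put
\begin{equation}\label{eq:tau}
\tau=\lambda^x\rho^y,\qquad
\Phi(a,b)=\br\bigl(\tau^N\mid\Hc_{a,b}\bigr).
\end{equation}
By \eqref{eq:rotation-orders}, $\tau$ does not depend on the choice of $x$ and
$y$, and $\tau^{ab}=\theta^{-1}$. Hence
\begin{equation}\label{eq:root-sum}
\Phi(a,b)\text{ is a sum of }\dim\Hc_{a,b}
\text{ roots of unity of order dividing }ab.
\end{equation}

\section{Integral lifts and $p$-adic continuity}\label{sec:lifts}

\subsection{The transfer operator}

Consider the commuting functors $L(X)=WX$ and $D(X)=WXV$ on $\Mc$. By
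Proposition~\ref{prop:induced}, the canonical surjection
$B_D\otimes B_L\to B_D\otimes_AB_L$ takes the form
\[
\bigoplus_iY_i\otimes e_iA\otimes B_L\longrightarrow
\bigoplus_iY_i\otimes e_iB_L.
\]
It has the bimodule section $y\otimes l\mapsto y\otimes e_i\otimes l$. Using
this section, define the bimodule map
\begin{equation}\label{eq:sigma}
\sigma:B_L\otimes B_D\longrightarrow B_L\otimes_AB_D
\simeq B_{DL}=B_{LD}\simeq B_D\otimes_AB_L
\longrightarrow B_D\otimes B_L.
\end{equation}
It does not depend on $a$ or $b$.

Let $a>b\ge1$ be coprime, and set $s=a-b$ and $t=b$. Then
$\Hc_{a,b}=\Tr(L^sD^t)$. Define an operator $\widehat\tau$ on
$\widehat\Hc=B_D^{\otimes t}\otimes B_L^{\otimes s}$ by
\begin{equation}\label{eq:transfer}
\begin{split}
&\widehat\tau(d_0\otimes\cdots\otimes d_{t-1}\otimes
l_0\otimes\cdots\otimes l_{s-1})\\
&\qquad=\sum d_1\otimes\cdots\otimes d_{t-1}\otimes d'\otimes
l_1\otimes\cdots\otimes l_{s-1}\otimes l',
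\end{split}
\end{equation}
where $\sigma(l_0\otimes d_0)=\sum d'\otimes l'$.

\begin{lemma}\label{lem:transfer}
The operators $\widehat\tau$ and $\tau$ have the same nonzero eigenvalues,
with the same multiplicities. In particular,
$\Phi(a,b)=\br(\widehat\tau^N)$.
\end{lemma}

\begin{proof}
Consider the directed graph with vertices $0,\ldots,a-1$ and edges
\[
i\xrightarrow{\ D\ }i+s\quad(0\le i<t),\qquad
i+t\xrightarrow{\ L\ }i\quad(0\le i<s).
\]
Place the tensor factors $d_i$ and $l_i$ on these edges, respectively. Each
vertex $v$ has exactly one outgoing edge, which ends at $v+s\bmod a$. Since
$s$ and $a$ are coprime, the graph is a single cycle.

Read the factors along the cycle, starting at a vertex $v$, and apply
\eqref{eq:composition}. This defines a surjection
$\pi_v:\widehat\Hc\to\Hc_{a,b}$. Its kernel is $R_0+\cdots+R_{a-1}$, where
$R_j$ is spanned by the relations that move an element of $A$ across the vertex
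$j$, from the incoming factor to the outgoing factor. By the description of
\eqref{eq:cyclic-map}, advancing the starting vertex along an $L$-edge composes
$\pi_v$ with $\lambda$. Advancing it along a $D$-edge composes $\pi_v$ with
$\lambda\rho$.

The operator $\widehat\tau$ acts in two steps. It first uses $\sigma$ to
replace the path
\[
t\xrightarrow{\ L\ }0\xrightarrow{\ D\ }s
\qquad\text{by}\qquad
t\xrightarrow{\ D\ }a\xrightarrow{\ L\ }s,
\]
and it then lowers all vertex labels by one. The first step preserves the class
read from the vertex $1$, since $\sigma$ lifts the identity of $B_{DL}$. Thus
$\pi_0\widehat\tau=\pi_1$. Suppose the path from $0$ to $1$ has $m$ edges of
type $D$ and $m'$ edges of type $L$. Then $ms-m't=1$, that is,
$ma-(m+m')b=1$. Therefore
\[
\pi_1=\lambda^{m+m'}\rho^m\pi_0=\tau\pi_0,
\qquad \pi_1\widehat\tau=\tau\pi_1.
\]

Since $\sigma$ factors through $B_L\otimes_AB_D$, we have
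$\widehat\tau R_0=0$. Since it is a bimodule map,
$\widehat\tau R_j\subseteq R_{j-1}$ for $j\ge1$. So $\widehat\tau$ is nilpotent
on $\ker\pi_1$ and induces $\tau$ on the quotient.
\end{proof}

\subsection{Lifting the weights}

Let $\Oc$ be the ring of integers of the unramified extension of $\Q_p$ with
residue field $\F$. The next lemma is a form of the classical congruences for
traces of powers; see \cite{Zarelua}. The point for us is that the modulus is
independent of the size of the matrix.

\begin{lemma}\label{lem:gauss}
Let $C$ be a square matrix over $\Oc$ with reduction $\overline C$. Then
\[
\tr\bigl(C^{q^j}\bigr)\equiv\br(\overline C)\pmod{q^j\Oc}\qquad(j\ge0).
\]
\end{lemma}

\begin{proof}
Write $\det(1-zC)=\prod_{k\ge1}(1-c_kz^k)$ in $\Oc[[z]]$. Logarithmic
differentiation gives $\tr(C^n)=\sum_{k\mid n}kc_k^{n/k}$. If $k\mid q^j$, then
$c_k^q\equiv c_k\pmod p$ implies
\[
kc_k^{q^{j+1}/k}\equiv kc_k^{q^j/k}\pmod{q^j}.
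\]
Every other divisor of $q^{j+1}$ is a multiple of $q^j$. Hence
$\tr(C^{q^{j+1}})\equiv\tr(C^{q^j})\pmod{q^j}$, and these traces converge.
Along $j=n!$, the $q^j$th power of an eigenvalue of $C$ tends to the
Teichm\"uller lift of its residue. The limit is therefore $\br(\overline C)$.
\end{proof}

Call $(a,b)$ \emph{admissible} if $a>b\ge1$ and the integers $a,b$ are coprime,
prime to $p$, and congruent to $1$ modulo $N$.

\begin{proposition}\label{prop:continuity}
There is a continuous function $\varphi:\Z_p^\times\to\Oc$ such that
$\Phi(a,b)=\varphi(a/b)$ for every admissible pair $(a,b)$.
\end{proposition}

\begin{proof}
Choose bases of $B_D$ and $B_L$, and choose once and for all a lift
$\widetilde\sigma(d',l'\mid l,d)\in\Oc$ of each matrix entry of $\sigma$.
Formula \eqref{eq:transfer} then defines a matrix $\widetilde\tau_{s,t}$ over
$\Oc$ that lifts $\widehat\tau$. In the expansion of a power of this matrix,
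the basis tensor reached after $i$ steps has the form
$(d_i,\ldots,d_{i+t-1};l_i,\ldots,l_{i+s-1})$. A closed path of length $n$ is
thus the same as a pair of $n$-periodic sequences of basis elements, and
\begin{equation}\label{eq:state-sum}
\tr\bigl(\widetilde\tau_{s,t}^{\,n}\bigr)
=\sum_{(d_i,\,l_i)_{i\in\Z/n}}\ \prod_{i\in\Z/n}
\widetilde\sigma(d_{i+t},l_{i+s}\mid l_i,d_i).
\end{equation}
The right side depends only on $(s,t)$ modulo $n$. Multiplying the index $i$ by
a unit of $\Z/n$ shows that it is also unchanged when $s$ and $t$ are
multiplied by the same unit.

Take $n=Nq^j$. For an admissible pair, $b$ is a unit modulo $n$ and
$(s,t)=b\,(a/b-1,1)$. Since $a/b\equiv1\pmod N$, the sum \eqref{eq:state-sum}
depends only on $a/b$ modulo $q^j$. By Lemmas~\ref{lem:transfer}
and~\ref{lem:gauss}, it is congruent to $\Phi(a,b)$ modulo $q^j$. Thus, for
admissible pairs,
\[
a/b\equiv a'/b'\pmod{q^j}\quad\Longrightarrow\quad
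\Phi(a,b)\equiv\Phi(a',b')\pmod{q^j}.
\]
The ratios of admissible pairs are dense in $\Z_p^\times$, and the assertion
follows.
\end{proof}

\section{Congruences at large primes}\label{sec:congruences}

For $\kappa\in\overline\Q_p$ and $u\in\Z_p^\times$ sufficiently close to $1$,
write $u^\kappa=\exp(\kappa\log u)$.

\begin{lemma}\label{lem:exponential}
There are finitely many distinct $\kappa_\nu\in\overline\Q_p$ and nonzero
polynomials $f_\nu$ over $\overline\Q_p$ such that, on an open subgroup of
$\Z_p^\times$,
\begin{equation}\label{eq:exponential}
\varphi(u)=\sum_\nu f_\nu(\log u)\,u^{\kappa_\nu}.
\end{equation}
\end{lemma}

\begin{proof}
Choose distinct primes $\ell_1,\ell_2$ not dividing $Np$. The powers of $q$ are
dense in an open subgroup $\Delta_k$ of $\Z_{\ell_k}^\times$, for $k=1,2$.
These subgroups have finite index. We can therefore choose a power $g>1$ of
$\ell_1$ and a power $h>1$ of $\ell_2$ with
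\[
g\equiv h\equiv1\pmod{2Np},\qquad h\in\Delta_1,\qquad g\in\Delta_2.
\]
Suppose $g^m>h^n$. The pair $(g^m,h^n)$ is admissible. For the integers $x,y$
in \eqref{eq:tau}, the residue of $-x$ modulo $g^m$ is $h^{-n}$, and that of
$y$ modulo $h^n$ is $g^{-m}$. Both residues are powers of $q$.
Propositions~\ref{prop:finite-rank} and~\ref{prop:continuity} give
\[
\varphi(g^mh^{-n})=\sum_{i=1}^r\alpha_i(g^m,-1)\,\beta_i(h^n,1).
\]
Hence
\begin{equation}\label{eq:determinant}
\det\bigl(\varphi(u_jv_k)\bigr)_{0\le j,k\le r}=0
\end{equation}
whenever the $v_k$ are nonpositive powers of $h$ and the $u_j$ are sufficiently
large powers of $g$. The powers of $g$ beyond any given bound are dense in the
closed subgroup of $\Z_p^\times$ generated by $g$. Let $U$ be the intersection
of this subgroup with the closed subgroup generated by $h$. It is open and
isomorphic to $\Z_p$. By continuity, applied first to the $u_j$ and then to the
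$v_k$, \eqref{eq:determinant} holds for all $u_j,v_k\in U$.

The translates of $\varphi|_U$ therefore span a space of dimension at most $r$
over $\Oc[1/p]$. Evaluation at finitely many points gives coordinates on this
space, so the action of $U$ by translation is continuous. On a smaller open
subgroup, it has the form $u\mapsto\exp(C\log u)$ for a matrix $C$. The Jordan
form of $C$ yields \eqref{eq:exponential}.
\end{proof}

We use two results from $p$-adic transcendence theory.
\begin{enumerate}
\item[(T1)] (Six exponentials theorem \cite{Serre}.) Let $x_1,x_2$ and
$y_1,y_2,y_3$ be two $\Q$-linearly independent families in $\overline\Q_p$,
with every $x_iy_j$ in the disc of convergence of $\exp$. Then at least one of
the six numbers $\exp(x_iy_j)$ is transcendental.
\item[(T2)] (Mahler \cite{Mahler}.) If $g_1,g_2\in1+2p\Z_p$ are
multiplicatively independent algebraic numbers, then $\log g_1/\log g_2$ is
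transcendental.
\end{enumerate}

\begin{proposition}\label{prop:powers}
In \eqref{eq:exponential}, every $\kappa_\nu$ is rational and every $f_\nu$ is
an algebraic constant.
\end{proposition}

\begin{proof}
Let $U\subseteq1+2p\Z_p$ be an open subgroup on which \eqref{eq:exponential}
holds and on which all $\kappa_\nu\log u$ lie in the disc of convergence of
$\exp$. Let $g>1$ be an integer in $U$ with $g\equiv1\pmod N$. For $m\ge1$,
\[
\Phi(g^m,1)=\sum_\nu f_\nu(m\log g)\,(g^{\kappa_\nu})^m.
\]
The numbers $g^{\kappa_\nu}$ are distinct, so they are exactly the roots of the
minimal linear recurrence of this sequence. The terms of the sequence are
algebraic. The coefficients of that recurrence are the unique solution of a
linear system formed from the terms, so they are algebraic too. Hence every
$g^{\kappa_\nu}$ is algebraic. Solving a second linear system, we see that
each polynomial $f_\nu(z\log g)$ in $z$ has algebraic coefficients.

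Choose three multiplicatively independent integers $g_1,g_2,g_3$ of this kind.
If $\kappa_\nu$ were irrational, then (T1) would fail for the families
$1,\kappa_\nu$ and $\log g_1,\log g_2,\log g_3$. If $f_\nu$ had degree $e\ge1$
and leading coefficient $c$, then $c(\log g_1)^e$ and $c(\log g_2)^e$ would be
algebraic, contrary to (T2).
\end{proof}

\begin{corollary}\label{cor:congruence}
There are $M\ge1$ and $c\in\overline\Q$ with the following property. For all
sufficiently large primes $\ell\equiv1\pmod M$,
\[
\Gamma([W]^\ell,[V])\equiv c
\]
modulo every prime of $\overline\Q$ above $\ell$.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:powers}, we have
$\varphi(u)=\sum_\nu c_\nu u^{\kappa_\nu}$ on some subgroup $1+p^j\Z_p$, with
distinct rational $\kappa_\nu$ and nonzero algebraic $c_\nu$. Put $M=Np^j$. Let
$c$ be the coefficient of $u^0$, and put $c=0$ if this term is absent.

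Let $\ell\equiv1\pmod M$ be a prime such that all $c_\nu$ are units above
$\ell$. Let $\mathrm v$ be a valuation of $\overline\Q$ with
$\mathrm v(\ell)=1$. The number $\ell^{\kappa_\nu}$ is algebraic, and the term
$c_\nu\ell^{\kappa_\nu}$ of $\Phi(\ell,1)=\varphi(\ell)$ has valuation
$\kappa_\nu$. These valuations are distinct and $\Phi(\ell,1)$ is an algebraic
integer, so no $\kappa_\nu$ is negative. Thus $\mathrm v(\Phi(\ell,1)-c)>0$.
On the other hand, \eqref{eq:root-sum} gives
$\mathrm v(\Phi(\ell,1)-\dim\Hc_{\ell,1})>0$. Apply
Lemma~\ref{lem:dimension}.
\end{proof}

\section{Cyclotomicity of Grothendieck rings}\label{sec:cyclotomic}

Retain the module $E$, the cell $\Jc$ and the bimodule $I$ of
Section~\ref{sec:cell-category}. For simple $K_\C$-modules $E_1,E_2$, let
$m(E_1,E_2)$ be the multiplicity of $E_1\otimes E_2^*$ as a composition factor
of the bimodule $I\otimes\C$. In terms of characters,
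\begin{equation}\label{eq:characters}
\Gamma(w,v)=\sum_{E_1,E_2}m(E_1,E_2)\,\chi_{E_1}(w)\,\chi_{E_2}(v).
\end{equation}
The simple modules are defined over $\overline\Q$. For
$\gamma\in\Gal(\overline\Q/\Q)$, write $\gamma E_1$ for the simple module whose
character on $K$ is $\gamma\circ\chi_{E_1}$.

\begin{theorem}\label{thm:multiplicities}
There is $M\ge1$ such that
\[
m(\gamma E_1,E_2)=m(E_1,E_2)
\]
for all $\gamma\in\Gal(\overline\Q/\Q(\zeta_M))$ and all simple modules
$E_1,E_2$ not annihilated by $K_\succeq$.
\end{theorem}

\begin{proof}
Choose $M$ for which Corollary~\ref{cor:congruence} holds for all of the
finitely many pairs $W,V\in\Jc$. Let $\Omega$ be a finite Galois extension of
$\Q$ containing $\zeta_M$ and the values on $K$ of all irreducible characters.
For $\gamma\in\Gal(\Omega/\Q(\zeta_M))$, put
\[
\Gamma_\gamma(w,v)
=\sum_{E_1,E_2}m(E_1,E_2)\,\gamma(\chi_{E_1}(w))\,\chi_{E_2}(v).
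\]
Let $w=[W]$ and $v=[V]$ with $W,V\in\Jc$, and let $c$ be the corresponding
constant in Corollary~\ref{cor:congruence}. By the Chebotarev density theorem,
$\gamma$ is the Frobenius element of infinitely many primes $\mathfrak l$ of
$\Omega$. The rational primes $\ell$ below them satisfy $\ell\equiv1\pmod M$.
The eigenvalues of $w$ are algebraic integers, so
\[
\chi_{E_1}(w^\ell)\equiv\chi_{E_1}(w)^\ell\equiv\gamma(\chi_{E_1}(w))
\pmod{\mathfrak l}.
\]
By \eqref{eq:characters}, the algebraic number $\Gamma_\gamma(w,v)-c$ has
positive valuation at primes above infinitely many $\ell$. It is therefore
zero. Since $c$ does not depend on $\gamma$, we obtain
$\Gamma_\gamma(w,v)=\Gamma(w,v)$.

Both bilinear forms vanish when one argument lies in $K_\succ$, because
$K_\succ$ annihilates $I$ on both sides. So they agree on
$K_\succeq\times K_\succeq$. The ideal $K_\succeq\otimes\C$ maps onto the
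product of the algebras $\End_\C(E_1)$, taken over the simple modules it does
not annihilate. The restrictions of their characters to $K_\succeq$ are thus
linearly independent. Comparing coefficients in $\Gamma_\gamma=\Gamma$ proves
the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:specialization}, we may work over a finite field. Let $E$ be
a simple $K_\C$-module, and let $M$ be as in
Theorem~\ref{thm:multiplicities}. By \eqref{eq:apex}, $m(E,E)\ge1$. Hence
$m(\gamma E,E)\ge1$ for every $\gamma$ fixing $\zeta_M$, and
$\gamma E\otimes E^*$ is a subquotient of the bimodule $K_\C$.

A central element $z\in K$ has equal left and right actions on this
subquotient. If $z$ acts on $E$ by the scalar $\omega$, it follows that
$\gamma(\omega)=\omega$. Since $\omega$ is an algebraic integer, it lies in
$\Z[\zeta_M]$. Replace $M$ by a common multiple of the integers obtained from
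the finitely many simple modules. Then every character of the center of
$K\otimes\Q$ takes values in $\Q(\zeta_M)$. These characters correspond
bijectively and Galois-equivariantly to the primitive central idempotents of
$K\otimes\overline\Q$. This proves both forms of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:applications}]
(1) In the commutative case, the irreducible representations are
one-dimensional and every element is central. In the semisimple case,
Theorem~\ref{thm:main} shows that $K(\Cc)\otimes\Q(\zeta_M)$ is a product of
central simple algebras over $\Q(\zeta_M)$. By class field theory, a central
simple algebra over a number field is split by a cyclotomic extension. The
Grothendieck ring of a fusion category is a based ring of finite rank, so it
is semisimple over $\Q$ \cite[Section~3.1]{EGNO}.

(2) The direct sums of summands of the modules $X^{\otimes n}$, $n\ge0$, form a
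finitary monoidal category. Its split Grothendieck ring is a commutative
subring of the Green ring. Apply Theorem~\ref{thm:main} to the element $[X]$.

(3) Let $\mathcal D$ be a finite tensor category, with simple objects $X_i$ and
projective covers $P_i$. The direct sums of copies of $\one$ and of the $P_i$
form a finitary monoidal category $\Cc$. The regular element
\[
R=\sum_i\FPdim(X_i)[P_i]
\]
satisfies $[X]R=R[X]=\FPdim(X)R$ for every object $X$
\cite[Proposition~6.1.11]{EGNO}. Hence $R/\FPdim(R)$ is a central idempotent of
$K(\Cc)\otimes\C$. By Theorem~\ref{thm:main}, its coefficients lie in a
cyclotomic field. Dividing by the coefficient with $X_i=\one$ shows that every
$\FPdim(X_i)$ does too. Frobenius--Perron dimensions are algebraic integers and
are additive on exact sequences, so the assertion follows.
\end{proof}

For example, consider the commutative fusion ring with basis $1,x,y$ and
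\[
x^2=1+2y,\qquad xy=2x+y,\qquad y^2=1+x+2y.
\]
Here $y^3-4y^2+2y+2=0$. This cubic is irreducible and has discriminant $148$,
so its Galois group is $S_3$. The ring is therefore not the split Grothendieck
ring of a finitary monoidal category in any characteristic.

Finally, the restrictions on small dimensions found in \cite{CMS} for complex
fusion categories depend only on cyclotomicity, and so they extend as well.

\begin{corollary}\label{cor:gap}
Let $X$ be an object of a finite tensor category over an algebraically closed
field. If $2<\FPdim(X)<76/33$, then $\FPdim(X)$ is one of
\[
\frac{\sqrt7+\sqrt3}{2},\qquad \sqrt5,\qquad 1+2\cos\frac{2\pi}{7},\qquad
\frac{1+\sqrt5}{\sqrt2},\qquad \frac{1+\sqrt{13}}{2}.
\]
\end{corollary}

\begin{proof}
By \cite[Section~1]{CMS}, these are the only real cyclotomic integers in the
interval $(2,76/33)$ that have maximal absolute value among their conjugates.
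The number $\FPdim(X)$ is a cyclotomic integer by
Theorem~\ref{thm:applications}(3). It has the maximality property because it
is the Perron--Frobenius eigenvalue of a matrix with nonnegative integer
entries.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AY}
M.~Asaeda and S.~Yasuda,
\emph{On Haagerup's list of potential principal graphs of subfactors},
Comm. Math. Phys. \textbf{286} (2009), 1141--1157.

\bibitem{BEO}
D.~Benson, P.~Etingof and V.~Ostrik,
\emph{New incompressible symmetric tensor categories in positive
characteristic}, Duke Math. J. \textbf{172} (2023), 105--200.

\bibitem{dBG}
J.~de~Boer and J.~Goeree,
\emph{Markov traces and $\mathrm{II}_1$ factors in conformal field theory},
Comm. Math. Phys. \textbf{139} (1991), 267--304.

\bibitem{CMS}
F.~Calegari, S.~Morrison and N.~Snyder,
\emph{Cyclotomic integers, fusion categories, and subfactors},
Comm. Math. Phys. \textbf{303} (2011), 845--896.

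\bibitem{CG}
A.~Coste and T.~Gannon,
\emph{Remarks on Galois symmetry in rational conformal field theories},
Phys. Lett. B \textbf{323} (1994), 316--321.

\bibitem{CF}
K.~Coulembier and J.~Flake,
\emph{The Benson--Etingof--Ostrik conjecture for finite tensor categories},
arXiv:2610.04096.

\bibitem{Cyclic}
\emph{A cyclic trace formula and the classification of Hopf algebras of prime
dimension}, arXiv:2612.40999.

\bibitem{EGNO}
P.~Etingof, S.~Gelaki, D.~Nikshych and V.~Ostrik,
\emph{Tensor categories}, Math. Surveys Monogr. \textbf{205},
Amer. Math. Soc., 2015.

\bibitem{ENO}
P.~Etingof, D.~Nikshych and V.~Ostrik,
\emph{On fusion categories}, Ann. of Math. (2) \textbf{162} (2005), 581--642.

\bibitem{Kaledin}
D.~Kaledin, \emph{Trace theories and localization},
Contemp. Math. \textbf{643} (2015), 227--262.

\bibitem{KSZ}
Y.~Kashina, Y.~Sommerh\"auser and Y.~Zhu,
\emph{On higher Frobenius--Schur indicators},
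Mem. Amer. Math. Soc. \textbf{181} (2006), no.~855.

\bibitem{KMMZ}
T.~Kildetoft, M.~Mackaay, V.~Mazorchuk and J.~Zimmermann,
\emph{Simple transitive $2$-representations of small quotients of Soergel
bimodules}, Trans. Amer. Math. Soc. \textbf{371} (2019), 5551--5590.

\bibitem{KM}
T.~Kildetoft and V.~Mazorchuk,
\emph{Special modules over positively based algebras},
Doc. Math. \textbf{21} (2016), 1171--1192.

\bibitem{Mahler}
K.~Mahler, \emph{\"Uber transzendente $P$-adische Zahlen},
Compositio Math. \textbf{2} (1935), 259--275.

\bibitem{MM}
V.~Mazorchuk and V.~Miemietz,
\emph{Cell $2$-representations of finitary $2$-categories},
Compos. Math. \textbf{147} (2011), 1519--1545.

\bibitem{NS}
S.-H.~Ng and P.~Schauenburg,
\emph{Congruence subgroups and generalized Frobenius--Schur indicators},
Comm. Math. Phys. \textbf{300} (2010), 1--46.

\bibitem{Ocneanu}
A.~Ocneanu,
\emph{Quantized groups, string algebras and Galois theory for algebras},
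in: Operator algebras and applications, Vol.~2, London Math. Soc. Lecture Note
Ser. \textbf{136} (1988), 119--172.

\bibitem{OpenAI}
OpenAI,
\emph{Fiber functors for finite symmetric tensor categories in positive
characteristic}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{Ostrik}
V.~Ostrik, \emph{On symmetric fusion categories in positive characteristic},
Selecta Math. (N.S.) \textbf{26} (2020), Paper No.~36.

\bibitem{Serre}
J.-P.~Serre, \emph{D\'ependance d'exponentielles $p$-adiques},
S\'eminaire Delange--Pisot--Poitou \textbf{7} (1965/66), exp.~15.

\bibitem{Zarelua}
A.~V.~Zarelua,
\emph{On congruences for the traces of powers of some matrices},
Proc. Steklov Inst. Math. \textbf{263} (2008), 78--98.

\end{thebibliography}

\end{document}
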